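\documentclass{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{Radiative transfer, enhanced backscattering and light trapping\\ between rough interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

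\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Helmholtz equation in a thick plate bounded by two stationary random interfaces. The height and the correlation length of the interfaces are of the order of the wavelength. No smallness is required of the heights, the slopes or the contrast, and the absorption per crossing may be any positive number. In the limit of large thickness we prove that the non-specular reflection and transmission amplitudes are jointly Gaussian, and we compute their covariance to all orders of multiple scattering. The covariance is given by a radiative transfer equation, whose boundary kernel comes from the exact scattering operator of one interface, together with one interference term. This term produces an enhanced backscattering cone, at whose center the intensity diffused more than once is exactly doubled. We also prove that the absorbed power is self-averaging and obeys Yablonovitch's light-trapping law as the absorption tends to zero. For every non-flat interface law in our class, at almost every frequency, the cone is present and the light-trapping bound is attained.
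\end{abstract}

\tableofcontents

\section*{Introduction}

A wave that enters a frosted window, a textured solar cell or a sheet of ice meets the same two rough boundaries many times before it leaves or is absorbed. Three rules are used to predict the outcome. The first is radiative transfer: power moves along rays and is redistributed at each encounter by a fixed kernel, as if the boundary had been drawn afresh. The second corrects the first in a narrow cone around the backward direction, where a path and its reversal interfere and the multiply scattered intensity is doubled \cite{AWM}. The third is the light-trapping law of Yablonovitch \cite{Y}: a texture raises the absorption of a weakly absorbing plate by a factor that depends only on the refractive indices. The purpose of this paper is to derive all three from the Helmholtz equation.

Our starting point is the work of Gomez and S{\o}lna \cite{GS}, continued in \cite{GS2}, on a single encounter with an interface whose height is comparable to the wavelength. In a paraxial scaling, and from a leading-order form of the continuity relations in which the interface acts as a phase screen, they obtain a scattering distribution and Gaussian speckle. They note that enhanced backscattering does not occur in that setting. We keep their critical height, take the shortest correlation length they allow, and let the wave come back. The questions are then: (\emph{i}) do repeated encounters with one frozen interface behave as independent events, and with which kernel? (\emph{ii}) which interference effects survive?

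Enhanced backscattering by rough films has been computed and observed \cite{LMM,GLMM}, and is explained by a double-passage argument \cite{J}. Transport conditions at rough boundaries have been derived by formal asymptotics for weak roughness \cite{BKPR} and by diagrammatic approximations \cite{SB}. Interference corrections to transport in a slab with flat faces are discussed in \cite{MCG}. For bulk randomness in the paraxial regime there are proofs of enhanced backscattering \cite{GaS} and of Gaussian speckle \cite{BN}. The deterministic theory of unbounded rough surfaces \cite{CM,CE,LR} gives well-posedness but no statistics. We know of no published proof of the three rules above for repeated scattering by rough interfaces.

There are three difficulties. First, each face scatters at order one, so there is no Born series to sum, and waves running along the face decay only like $|x|^{-2}$, which is not integrable. We treat the face as a whole, by a Rellich identity as in \cite{CM,LR} and a weighted commutator estimate modeled on \cite{CE}. Second, a returning wave is correlated with the face it returns to. Third, the cone carries a vanishing fraction of the power, so no approximation in the energy norm can detect it. The last two difficulties are resolved by one estimate, Proposition \ref{prop:deloc}, which says that the exact field does not concentrate on the faces. Its proof uses resampling of the medium, a method familiar from stochastic homogenization \cite{GO} and combined with $\ell^p$ resolvent bounds for the Anderson model in \cite{BDH}. After this estimate only finitely many diagrams, in the spirit of \cite{EY}, have to be evaluated.

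Section \ref{sec:sum} summarizes the results and Section \ref{sec:model} gives the model. Sections \ref{sec:face} and \ref{sec:plate} treat one face and then the plate. The main theorems are stated in Sections \ref{sec:speckle} and \ref{sec:trap}. Sections \ref{sec:pf1}--\ref{sec:pf3} and the appendices contain the proofs.

\section{Summary of results}\label{sec:sum}

The wavelength is of order one and the plate has thickness $1/\e$. Its wavenumber is $k_0$, those of the outer media are $k_1$ and $k_2$, and a normal crossing multiplies the power by $e^{-2a}$, with $a>0$ arbitrary.

Each face has an exact scattering operator. It defines a boundary operator $\cB$, with a specular and a diffuse part, which conserves power and is reciprocal. Let $\cF$ denote free flight from one face to the other. Theorem \ref{th:main} shows that the non-specular amplitudes of the plate become circular Gaussian as $\e\to0$. Away from the backward direction their mean intensity is given by the transport equation
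\[
I=J+\cB\cF I,
\]
where $J$ is the radiance diffused out of the coherent wave.

Near the backward direction this prediction fails. For a narrow oblique beam with lateral wave vector $\eta$, the mean intensity returned with lateral wave vector $-\eta-\e\nu$ tends to
\begin{equation}\label{eq:cone}
\cI(\nu)=\cI_1+\int_{\R^2}(1+\cos\nu\cdot Y)\,\mu(Y)\,dY
\end{equation}
(Corollary \ref{cor:cone}). Here $\cI_1$ comes from paths with one diffuse encounter. The function $\mu\ge0$ is the density, computed from the transport equation, of the offset between entry and exit for all other paths. This is the line shape of \cite{AWM}.

Finally, the absorbed power has a deterministic limit (Theorem \ref{th:trap}). For a dense plate under isotropic illumination the absorbed fraction is
\begin{equation}\label{eq:yab}
\frac{4k_0^2}{k_1^2+k_2^2}\,2a\,(1+o(1)),\qquad a\to0,
\end{equation}
for every non-flat texture at almost every frequency. With $n=k_0/k_1$, the prefactor is $2n^2$ for a free-standing plate, and it approaches $4n^2$ when $k_2\ll k_1$, so that the back face is almost closed.

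The limit $\e\to0$ is always taken at fixed $a>0$. We do not treat $a=0$, polarization, or the enhancement produced within a single surface with deep valleys \cite{OM}.

\section{The physical model}\label{sec:model}

\paragraph{The wave equation.}
Write points as $(x,z)\in\R^2\times\R$, and put $z_1=z$ and $z_2=\e^{-1}-z$. Face $j\in\{1,2\}$ is the graph $z_j=V_j(x)$, with $|V_j|<H$. We consider
\begin{equation}\label{eq:helm}
\Delta u+\kappa(x,z)^2u=0,\qquad
\kappa(x,z)=\begin{cases}\kappa_j^\e&\text{if }z_j<V_j(x),\ j=1,2,\\ \kappa_0^\e&\text{otherwise.}\end{cases}
\end{equation}
Here $\kappa_j^\e=k_j+i\e a_j$ and $k_j=\omega/c_j>0$, with $c_0\ne c_1$, $c_0\neq c_2$, $a:=a_0>0$ and $a_1,a_2\ge0$. The choice $a_1=a_2=0$ is an absorbing plate. The choice $a_j\propto1/c_j$ is the Fourier--Laplace transform of the lossless wave equation.

Let $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)dx$ and $\la x\ra=(1+|x|^2)^{1/2}$. For $\kappa=(\kappa_0,\kappa_1,\kappa_2)$ set $\beta_j^\kappa(\xi)=(\kappa_j^2-|\xi|^2)^{1/2}$, taking the root with positive imaginary part, or the nonnegative one if the roots are real. We write $\beta_j^\e$ when $\kappa=\kappa^\e$ and $\beta_j$ when $\kappa=k$. Functions of $\xi$ act as Fourier multipliers.

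A solution of \eqref{eq:helm} lies in $H^2$ of every horizontal slab of finite thickness and satisfies
\[
\hat u=\hat\varphi_je^{i\beta_j^\e z_j}+\hat\varphi_j^{\rm out}e^{-i\beta_j^\e z_j}\qquad\text{for }z_j\le-H,
\]
where $\varphi=(\varphi_1,\varphi_2)$ is the prescribed incident wave. We set $\mathbf S\varphi=(\beta_j^\e\varphi_j^{\rm out})_{j=1,2}$.

There are four \emph{channels} $\alpha$: the outer side $j^-$ and the inner side $j^+$ of each face. They carry the wavenumbers $k_{j^-}=k_j$ and $k_{j^+}=k_0$, the corresponding $\beta_\alpha$, and basis vectors $\mathbf e_\alpha$ of $\mathbb C^4$. The pairing $(f,g)=\int f\cdot g$ is bilinear, and $B^t$ is the transpose of $B$ for this pairing.

\paragraph{The parameter scaling.}
In units of the thickness the faces have the form $\e V_j(X/\e)$. This is the scaling $\gamma=1$ of \cite{GS}. To resolve angles of order $\e$ we use beams whose width is comparable to the thickness. Fix a radial $\chi\in C_c^\infty(\R^2;[0,1])$ equal to $1$ for $|\xi|\le1+\max k_j$. A \emph{beam} with outer channel $\alpha$, direction $|\eta|<\min(k_0,k_\alpha)$ and profile $\Phi\in C_c^\infty(\R^2)$ is
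\[
\varphi(x)=\e\,\Phi^\e(\e x)\,e^{i\eta\cdot x}\mathbf e_\alpha,\qquad \Phi^\e=\chi(\sqrt\e D)\Phi .
\]
The cutoff only removes evanescent modes. Indeed $\Phi^\e\to\Phi$ in the Schwartz space, and $\hat\varphi$ is supported within $O(\sqrt\e)$ of $\eta$. For two beams we study the amplitude
\[
Z^\e(\psi,\varphi)=\e^{-1}(\psi,\mathbf S\varphi).
\]
It is the component of the outgoing wave along the time reversal of $\psi$. The receiver is in the specular direction if $\eta_\psi+\eta_\varphi=0$. It is in the backward direction if $\psi$ and $\varphi$ have the same channel and direction.

\paragraph{Random fluctuations.}
The fields $V_1,V_2$ are independent, jointly measurable and stationary. We assume that there are independent random elements $\zeta_m$, $m\in\mathbb Z^2$, and $\ell_c\ge1$ such that $(V_1,V_2)(x)$ is a function of the $\zeta_m$ with $|m-x|\le\ell_c$. A bounded function of white noise, or of a Poisson process, convolved with a compactly supported kernel is an example. No smoothness is needed. Face $j$ is \emph{non-flat} if $\operatorname{Var}V_j(0)>0$.

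Let $\partial_mF$ be the change in $F$ when $\zeta_m$ is replaced by an independent copy. If $|\partial_mF|\le D_m$, where $D_m$ depends only on the original variables, then
\begin{equation}\label{eq:ES}
\|F-\E F\|_{L^p(\Omega)}\le C_p\Big\|\Big(\sum_mD_m^2\Big)^{1/2}\Big\|_{L^p(\Omega)},\qquad 2\le p<\infty .
\end{equation}
This is the moment form of the Efron--Stein inequality \cite{BBLM}.

\section{Reflection and transmission at one rough face}\label{sec:face}

In this section each face separates two half-spaces, and $\kappa$ is a free parameter. Operators are direct sums over the two faces, and $\Sigma$ is the disjoint union of the two strips $\R^2\times(-H,H)$. Let $B_m\subset\Sigma$ be the part where $|x-m|\le\ell_c$, and put
\[
|w|_m=\|w\|_{L^2(B_m)},\qquad \|w\|_p=\Big(\sum_m|w|_m^p\Big)^{1/p}.
\]
On $\R^2$, $\|\cdot\|_p$ is the $L^p$ norm. For $p\geq2$ it dominates its cellwise analogue, and the two are equivalent for band-limited functions.

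\subsection{The scattering operator}

Consider first a flat face $j$ at $z=0$, and drop the superscript $\kappa$. Let $u_\pm(\xi,z)$ be the $C^1$ solutions of the transformed equation with $u_+=e^{i\beta_0z}$ for $z>0$ and $u_-=e^{-i\beta_jz}$ for $z<0$. We use three multipliers: the outgoing Green operator $G$ on $L^2(\Sigma)$, the map $E$ from incoming amplitudes to the field in the strip, and the Fresnel matrix $S^\flat$. Their symbols are
\[
G=\frac{i\,u_-(z\wedge z')u_+(z\vee z')}{\beta_0+\beta_j},\qquad
E=\frac{2\chi\,(\beta_ju_+,\ \beta_0u_-)}{\beta_0+\beta_j},\qquad
S^\flat=\frac{\chi^2}{\beta_0+\beta_j}\begin{pmatrix}\beta_j(\beta_j-\beta_0)&2\beta_0\beta_j\\2\beta_0\beta_j&\beta_0(\beta_0-\beta_j)\end{pmatrix}.
\]
The roughness is the potential $q=(\kappa_j^2-\kappa_0^2)(1_{z<V_j}-1_{z<0})$. Set
\begin{equation}\label{eq:US}
U=(1-Gq)^{-1}E,\qquad S=S^\flat+\tfrac i2E^tqU .
\end{equation}
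Apart from the cutoffs $\chi$, $Uv$ is the exact field generated by the incoming amplitudes $v\in L^2(\R^2;\mathbb C^4)$, and $(Sv)_\alpha$ is $\beta_\alpha$ times the outgoing amplitude in channel $\alpha$. Reciprocity is the identity $S^t=S$.

\begin{lemma}\label{lem:face}
There is a neighborhood $\cK$ of $k$ in $\{\Im\kappa_j\ge0\}$ such that the following hold, uniformly in $\kappa\in\cK$ and in measurable $|V_j|<H$.
\begin{enumerate}
\item $G$, $(1-Gq)^{-1}$, $U$ and $S$ are bounded on $L^2$ and uniformly norm-continuous in $\kappa$. The operators $U:L^2\to H^2(\Sigma)$ and $\beta^{-1}S:L^2\to L^2$ are bounded.
\item $U$ and $S$ are bounded for the norms $\|\la x/R\ra^{1/2}\cdot\|_2$, uniformly in $R\ge1$. They are bounded and uniformly norm-continuous in $\kappa$ for $\|\cdot\|_p$, $2\le p<\infty$.
\item If $\kappa=k$ and each $\hat v_\alpha$ is supported in $|\xi|<k_\alpha$, then
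$\sum_\alpha\int_{|\xi|<k_\alpha}\beta_\alpha^{-1}|\widehat{Sv}_\alpha|^2=\sum_\alpha\int\beta_\alpha|\hat v_\alpha|^2$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:face}. If primes refer to a second pair of faces, the resolvent identity gives
\begin{equation}\label{eq:sens}
S'-S=\tfrac i2U^t(q'-q)U'=U^t\tau U,\qquad \tau=\tfrac i2(q'-q)\big[1+(1-Gq')^{-1}G(q'-q)\big].
\end{equation}
When $\zeta_m$ is resampled, $\tau=1_{B_m}\tau1_{B_m}$, and $\tau$ is bounded and uniformly continuous in $\kappa$.

We write $\bar S=\E S$, which is a Fourier multiplier, and $\mathring S=S-\bar S$. The superscript $\delta$ means $\kappa_j=(\omega+i\delta)/c_j$.

\begin{lemma}\label{lem:cum}
For $\delta>0$ the kernel of $\bar S^\delta$ is a Schwartz function. Every joint cumulant of entries of $S^\delta(x_1,y_1),\dots,S^\delta(x_r,y_r)$ and of their conjugates is $O(\la D\ra^{-N})$ for all $N$, where $D$ is the diameter of the $2r$ points.
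\end{lemma}

\begin{proof}
The form of $-\Delta-(\omega+i\delta)^2/c^2$ is coercive after multiplication by a constant, uniformly in $V_j$. It stays coercive under conjugation by a small exponential weight. So its inverse $\mathcal G$, and $(1-Gq)^{-1}=1+\mathcal Gq$, decay exponentially off the diagonal. The symbols of $E$ and $S^\flat$ are smooth and compactly supported. Hence $|U(\cdot,y)|_m=O(\la m-y\ra^{-N})$ and $S(x,y)=O(\la x-y\ra^{-N})$. By \eqref{eq:sens}, changing the faces outside the ball $B(x,R)$ changes $S(x,y)$ by $O(R^{-N})$.

If some $|x_i-y_i|\ge D/4$, the cumulant is small by the kernel bound. Otherwise the $x_i$ split into two groups at distance at least $D/2r$. For large $D$, up to errors $O(D^{-N})$, the two groups of variables are then independent, and the cumulant vanishes.
\end{proof}

\subsection{The scattering distribution}

A \emph{plane wave} is a function $f=ve^{i\eta\cdot x}$ with $v\in\mathbb C^4$. Fix a real $h\in C_c^\infty(\R^2)$ with $\int h^4=1$, put $h_R=h(\cdot/R)$, and let $Y_R(f_1,f_2)=R^{-1}(h_Rf_1,\mathring S\,h_Rf_2)$.

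\begin{proposition}\label{prop:sigma}
For $\kappa=k$ the covariance per unit area
\[
\sigma(f_1,f_2;f_3,f_4)=\lim_{R\to\infty}\E\big[Y_R(f_1,f_2)\overline{Y_R(f_3,f_4)}\big]
\]
exists. It is bounded for $|v_i|\le1$, and it vanishes unless $\eta_1+\eta_2=\eta_3+\eta_4$. The quantities $\sigma$ and $\bar S(\xi)$ are the uniform limits of their counterparts $\sigma^\delta$ and $\bar S^\delta(\xi)$ as $\delta\to0$.

On $\mathcal D=\{(\alpha,\xi):|\xi|<k_\alpha\}$ put
\[
f_{\alpha,\xi}=(2\pi\beta_\alpha(\xi))^{-1/2}e^{i\xi\cdot x}\mathbf e_\alpha,\qquad
\cA_{\alpha\alpha'}(\xi,\eta)=\sigma(f_{\alpha,-\xi},f_{\alpha',\eta};f_{\alpha,-\xi},f_{\alpha',\eta})\ge0,
\]
\begin{equation}\label{eq:B}
(\cB I)_\alpha(\xi)=\sum_{\alpha'}\Big[\frac{|\bar S_{\alpha\alpha'}(\xi)|^2}{\beta_\alpha(\xi)\beta_{\alpha'}(\xi)}I_{\alpha'}(\xi)+\int\cA_{\alpha\alpha'}(\xi,\eta)I_{\alpha'}(\eta)\,d\eta\Big],
\end{equation}
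where only points of $\mathcal D$ contribute. Then $\int_{\mathcal D}\cB I=\int_{\mathcal D}I$ for $I\in L^1(\mathcal D)$, and $\cB1=1$.
\end{proposition}

\begin{proposition}\label{prop:pos}
If face $j$ is non-flat, then for almost every $\omega>0$ we have $\cA_{\alpha\alpha'}(\xi,\eta)>0$ for all $\alpha,\alpha'\in\{j^-,j^+\}$ and almost all $(\xi,\eta)$.
\end{proposition}

Both are proved in Appendix \ref{app:sigma}. The kernel $\cA$ takes the place of the scattering distribution of \cite{GS}. It contains all the multiple scattering that occurs within one face.

\section{Multiple reflections in the plate}\label{sec:plate}

Let $\Pi$ exchange $\mathbf e_{1^+}$ and $\mathbf e_{2^+}$ and annihilate the outer channels. One crossing of the plate is the multiplier
\[
P=\chi\,\frac{e^{i\beta_0^\e/\e}}{\beta_0^\e}\,\Pi .
\]
We keep $\kappa\in\cK$ as a free parameter in $U$ and $S$, while $P$ always contains the physical value $\kappa_0^\e$.

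\begin{lemma}\label{lem:contr}
After shrinking $\cK$, there is $\theta<1$ such that $\|(PS)^n\|\le C\theta^n$ on $L^2$ for small $\e$, uniformly in $\kappa$ and in the faces. For each beam $\varphi$, \eqref{eq:helm} has a unique solution. Up to $O(e^{-c/\e})$ in $L^2$, $\chi\mathbf S\varphi$ consists of the outer components of $S(1-PS)^{-1}\varphi$ with $\kappa=\kappa^\e$.
\end{lemma}

\begin{proof}
Since $\Re\beta_0^\e\,\Im\beta_0^\e=\e ak_0$, we have
\begin{equation}\label{eq:damp}
|e^{i\beta_0^\e/\e}|=e^{-ak_0/\Re\beta_0^\e}.
\end{equation}
Let $\Lambda=|e^{i\beta_0^\e/\e}/\beta_0^\e|^{1/2}$ on the inner channels and $\Lambda=0$ on the outer ones. Then $P=\Lambda\chi\Pi^\e\Lambda$ with $\|\Pi^\e\|\le1$. By \eqref{eq:damp}, $\Lambda$ converges uniformly to $\Lambda_0=1_{|\xi|<k_0}\beta_0^{-1/2}e^{-ak_0/2\beta_0}$. For $\kappa=k$, Lemma \ref{lem:face}(3) gives $\|\Lambda_0S\Lambda_0\|\le e^{-a}$. Hence $\|\Lambda S\Lambda\|\le\theta<1$ by continuity, which proves the first claim.

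Let $S^\circ$ be $S$ without the cutoffs. Between the strips, a solution is a sum of two counterpropagating waves. So \eqref{eq:helm} is equivalent to $v=\varphi+\Lambda\Pi^\e g$, where $v$ collects the incoming amplitudes and
\[
g=\Lambda S^\circ\varphi+\Lambda S^\circ\Lambda\Pi^\e g .
\]
On the support of $1-\chi$ we have $\Lambda\le e^{-c\la\xi\ra/\e}$, whereas the uncut symbols grow at most like $\la\xi\ra e^{H|\xi|}$. Removing the cutoffs therefore changes each operator in this equation by $O(e^{-c/\e})$. The remaining claims follow.
\end{proof}

Fix $1<s_0<1/\theta$. For complex $|s|\le s_0$ define
\[
T(s)=(1-sPS)^{-1},\qquad W(s)=UT(s),\qquad K(s)=sT(s)P=\sum_{n\ge1}s^nK_n,\qquad K_n=(PS)^{n-1}P .
\]
These operators are uniformly bounded on $L^2$ and uniformly continuous in $\kappa$. Also $K_n^t=K_n$. The function $W(1)\varphi$ is the field on the two faces.

When $\zeta_m$ is resampled, $T'-T=KU^t\tau UT'=K'U^t\tau UT$ by \eqref{eq:sens}. Inserting the second expression into the first gives
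\begin{equation}\label{eq:sens2}
\partial_mT=KU^t\tau(s)W,\qquad \partial_m(ST)=W^t\tau(s)W,\qquad \tau(s)=\tau+\tau UK'(s)U^t\tau .
\end{equation}
For the middle formula use $S'T'-ST=T^t(S'-S)T'$. Only $\tau(s)$ depends on the resampled variable. It is localized in $B_m$, analytic in $s$, bounded, and uniformly continuous in $\kappa$.

\begin{proposition}\label{prop:deloc}
For every beam $\varphi$ and $2\le p<\infty$,
\[
\E\|W(s)\varphi\|_p^p\le C_p\,\e^{p-2},
\]
uniformly in small $\e$, $\kappa\in\cK$ and $|s|\le s_0$, and locally uniformly in the direction of the beam.
\end{proposition}

This is the size of a function of amplitude $\e$ spread over an area $\e^{-2}$. The proof is in Section \ref{sec:pf1}. The estimate lets us truncate a single speckle amplitude at its own scale.

\begin{corollary}\label{cor:trunc}
Let $\eta_\psi+\eta_\varphi\ne0$ and $Z_n^\kappa=\e^{-1}(\psi,S(PS)^n\varphi)$. Uniformly in small $\e$, we have $\|Z_n^\kappa\|_{L^r(\Omega)}\le C_rs_0^{-n}$ for all $r<\infty$, and $\sum_nZ_n^\kappa$ is uniformly continuous in $\kappa\in\cK$ with values in $L^2(\Omega)$.
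\end{corollary}

\begin{proof}
The mean of $ST(s)$ is a Fourier multiplier, and $\hat\psi(-\cdot)$ and $\hat\varphi$ have disjoint supports. So $(\psi,ST(s)\varphi)$ is centered. By \eqref{eq:ES} and \eqref{eq:sens2}, its norm in $L^r(\Omega)$ is at most $C$ times that of $\|W\psi\|_4\|W\varphi\|_4$. Interpolating between $\|W\varphi\|_2\le C$ and Proposition \ref{prop:deloc} with $p$ large shows that $\e^{-1/2}\|W\varphi\|_4$ has bounded moments of all orders. Cauchy's formula on $|s|=s_0$ gives the first claim.

For the second, apply \eqref{eq:ES} to the difference for two values of $\kappa$, at $s=1$. The differences of the $\tau(s)$ are small in norm. For the differences $w$ of the fields, use $\|w\|_4\le\|w\|_2^{1/3}\|w\|_8^{2/3}$, in which the first factor is small and the second is of order $\e^{1/2}$ in $L^{12}(\Omega)$.
\end{proof}

\section{Speckle statistics and enhanced backscattering}\label{sec:speckle}

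From now on $\bar S$ and $\sigma$ refer to $\kappa=k$ unless stated otherwise. The variable $X=\e x$ is the macroscopic position.

\paragraph{The coherent wave.}
Let $\varphi$ be a beam with data $(\alpha,\eta,\Phi)$. Suppose that the Fabry--P\'erot phase $e^{i\beta_0(\eta)/\e}$ tends to a limit $\vartheta$, which is always true along a subsequence. With $\mathsf M(\xi)=\Pi\bar S(\xi)/\beta_0(\xi)$, set
\begin{equation}\label{eq:coh}
\bPhi_l(X)=\big(\vartheta e^{-ak_0/\beta_0(\eta)}\mathsf M(\eta)\big)^l\mathbf e_\alpha\,\Phi\Big(X-\frac{l\eta}{\beta_0(\eta)}\Big),\qquad \bPhi=\sum_{l\ge0}\bPhi_l .
\end{equation}
The series converges geometrically, because $|\bar S_{j^+j^+}|\le\beta_0$. The plane wave $\varphi_X=\bPhi(X)e^{i\eta\cdot x}$ is the coherent illumination of the faces near $X$.

\paragraph{The transport equation.}
Radiances are functions $I_\alpha(X,\xi)$ on $\R^2\times\mathcal D$. The operator $\cB$ acts at each $X$. Free flight is
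\[
(\cF I)_{j^+}(X,\xi)=e^{-2ak_0/\beta_0(\xi)}\,I_{(3-j)^+}\Big(X-\frac{\xi}{\beta_0(\xi)},\xi\Big),\qquad(\cF I)_{j^-}=0 .
\]
For two beams define the source
\[
J^{\varphi\varphi'}_\alpha(X,\xi)=\sigma(f_{\alpha,-\xi},\varphi_X;f_{\alpha,-\xi},\varphi'_X).
\]
It vanishes unless the two directions agree, and it is bounded by $C\beta_\alpha^{-1}|\bPhi||\bPhi'|\in L^1$. For two such sources set
\begin{equation}\label{eq:L}
L(J',J)=\sum_\alpha\iint J'_\alpha(X,-\xi)\,(\cF I)_\alpha(X,\xi)\,dXd\xi,\qquad\text{where } I=J+\cB\cF I .
\end{equation}
On $L^1$ we have $\|\cB\cF\|\le e^{-2a}$, and $\beta_0^{-1}\cF$ is bounded. So $I$ exists, and the Neumann series for $L$ converges absolutely.

\begin{theorem}\label{th:main}
Let $(\psi_b,\varphi_b)$ be finitely many pairs of beams. Assume that the vectors $d_b=\eta_{\psi_b}+\eta_{\varphi_b}$ satisfy $d_b+d_{b'}\ne0$ for all $b,b'$. Let $\e\to0$ along a sequence on which the Fabry--P\'erot phases converge. Then the amplitudes $Z^\e(\psi_b,\varphi_b)$ converge jointly, in law and with all moments, to a centered circular complex Gaussian vector with covariance
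\begin{equation}\label{eq:cov}
\E\big[Z(\psi,\varphi)\overline{Z(\psi',\varphi')}\big]
=\int\sigma(\psi_X,\varphi_X;\psi'_X,\varphi'_X)\,dX
+L(J^{\psi\psi'},J^{\varphi\varphi'})+L(J^{\psi\varphi'},J^{\varphi\psi'}).
\end{equation}
\end{theorem}

The proof is in Section \ref{sec:pf2}. The case $b=b'$ of the hypothesis excludes the specular direction.

The first two terms of \eqref{eq:cov} are radiative transfer. They describe one, and more than one, diffuse encounter with the faces. When $\varphi'$ and $\psi'$ are tilted from $\varphi$ and $\psi$ by angles of order $\e$, they also give the memory effect \cite{FKLS}. The last term is the only interference between distinct diffuse paths that survives. In the mean intensity it vanishes unless $\eta_\psi=\eta_\varphi$, and for $\psi=\varphi$ it equals the second term.

\begin{corollary}\label{cor:cone}
Let $\varphi$ have data $(1^-,\eta,\Phi)$, with $\Phi\neq0$ and $\operatorname{diam}\operatorname{supp}\Phi<2|\eta|/\beta_0(\eta)$. Let $\psi$ have data $(1^-,\eta,e^{i\nu\cdot X}\Phi)$. As $\e\to0$, $|Z^\e(\psi,\varphi)|^2$ converges in law and with all moments to an exponential variable whose mean has the form \eqref{eq:cone}. Here $\cI_1\ge0$ and $0\le\mu\in L^1(\R^2)$ do not depend on $\nu$, and $\int\mu=L(J^{\varphi\varphi},J^{\varphi\varphi})$. In particular
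\[
\cI(0)-\cI_1=2\Big(\lim_{|\nu|\to\infty}\cI(\nu)-\cI_1\Big).
\]
If face $1$ is non-flat, then $\mu\ne0$ for almost every $\omega$ and almost every admissible $\eta$. In that case $\cI$ has a strict maximum at $\nu=0$.
\end{corollary}

\begin{proof}
The term $\bPhi_l$ lives on face $1$ for even $l$ and on face $2$ for odd $l$. Terms on the same face have disjoint supports, and $\sigma$ does not couple the two independent faces. So $\vartheta$ drops out of \eqref{eq:cov}, and no subsequence is needed. The first term is a constant $\cI_1$.

Put $J=J^{\varphi\varphi}\ge0$. Where $\bPhi_l\neq0$, let $Y=X-l\eta/\beta_0(\eta)$ be the entry point. Then
\[
J^{\psi\psi}=J,\qquad J^{\psi\varphi}=e^{i\nu\cdot Y}J,\qquad J^{\varphi\psi}=e^{-i\nu\cdot Y}J .
\]
Expanding \eqref{eq:L} writes $L(J,J)$ as the mass of a positive measure on paths. Let $\mu$ be its image under the difference of the values of $Y$ at the two ends. This image has a density, because the displacement $l\xi/\beta_0(\xi)$ along the first flight is a diffeomorphic function of $\xi$. Since $\cI$ is real, \eqref{eq:cone} follows. The limit $|\nu|\to\infty$ is the Riemann--Lebesgue lemma.

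For the last claim, keep only the term $\cF\cB\cF$ in \eqref{eq:L}, and small lateral wave vectors. By Proposition \ref{prop:pos}, $J_{1^+}>0$ for almost every $\xi$ wherever $\Phi\ne0$. If face $2$ is non-flat, then $\cA_{2^+2^+}>0$ almost everywhere. If it is flat, its Fresnel coefficient is nonzero. In both cases the term is positive.
\end{proof}

\section{Light trapping}\label{sec:trap}

Assume here that $a_1=a_2=0$ and $k_0>\max(k_1,k_2)$. Fix a profile $\Phi\ne0$. Let $\mathsf a^\e(\alpha,\eta)$ be the absorbed fraction of the power of the beam $(\alpha,\eta,\Phi)$, that is, one minus the ratio of outgoing to incident flux. For an incident radiance $I^{\rm in}\in L^1(\mathcal D)$ on the outer channels, let $I$ be the $X$-independent solution of $I=\cB(I^{\rm in}+\cF I)$, and put
\[
\mathsf A(I^{\rm in})=\sum_{j=1,2}\int\big(1-e^{-2ak_0/\beta_0(\xi)}\big)I_{j^+}(\xi)\,d\xi .
\]

\begin{theorem}\label{th:trap}
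If $I^{\rm in}$ is bounded and compactly supported in $\mathcal D$, then
\[
\sum_\alpha\int\mathsf a^\e(\alpha,\eta)I^{\rm in}_\alpha(\eta)\,d\eta\longrightarrow\mathsf A(I^{\rm in})\qquad\text{in }L^2(\Omega)\text{ as }\e\to0 .
\]
The functional $\mathsf A$ is continuous on $L^1$. For isotropic illumination, $I^{\rm in}=1$ on both outer channels, it satisfies $\mathsf A\le8\pi k_0^2a$. If at least one face is non-flat, then for almost every $\omega$
\[
\lim_{a\to0}\mathsf A/a=8\pi k_0^2 .
\]
\end{theorem}

The incident power is $\pi(k_1^2+k_2^2)$, so the last statement is \eqref{eq:yab}. A flat plate does not attain the bound, because the directions $|\xi|>\max(k_1,k_2)$ are never populated. The proof is in Section \ref{sec:pf3}.

\section{Proof of Proposition \ref{prop:deloc}}\label{sec:pf1}

Put $\tn w_p=\e^{2/p-1}(\E\|w\|_p^p)^{1/p}$. The case $p=2$ is deterministic, so let $p>2$. We first show that a point source spreads out after any fixed number of crossings. We then sum the series by an absorption argument.

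\paragraph{Weighted bounds.}
By \eqref{eq:damp}, the symbol of $P$ and $\e$ times its gradient are bounded. So $P$ is bounded with the weight $\la\e x\ra$. By Lemma \ref{lem:face}(2), $(PS)^n$ has norm at most $C^n$ with the weight $\la\e x\ra^{1/2}$. Interpolate with Lemma \ref{lem:contr}. For some small $\rho>0$, $W(s)$ is then bounded with the weight $\la\e x\ra^\rho$, uniformly for $|s|\le s_0$. Consequently
\begin{equation}\label{eq:wt}
\sum_m\la\e m\ra^{2\rho}|w|_m^2\le C
\end{equation}
holds surely for $w=W(s)\varphi$ and for $w=UK_n\delta_0$. Here $K\delta_y$ is the kernel $K(\cdot,y)$, taken column by column.

\paragraph{The coherent propagator.}
Let $Q_l=(P\bar S)^{l-1}P$. Then $Q_l\delta_0=(\chi\Pi\bar S)^{l-1}\chi\Pi\,\Gamma_l$, where $\Gamma_l$ is the kernel of $(\beta_0^\e)^{-l}e^{il\beta_0^\e/\e}$. Put $r_t(X)=(|X|^2+t^2)^{1/2}$. By Weyl's identity, the kernel of $e^{it\beta_0^\e/\e}/\beta_0^\e$ at $X/\e$ is
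\[
g_t=\frac{\e\,e^{ik_0r_t/\e-ar_t}}{2\pi ir_t}.
\]
Thus $\Gamma_1(X/\e)=g_1$, and for $l\ge2$
\[
\Gamma_l(X/\e)=\frac{(-i/\e)^{l-1}}{(l-2)!}\int_l^\infty(t-l)^{l-2}g_t\,dt .
\]
The phase has derivative $k_0t/r_t\ge c/\la X\ra$. Integrating by parts $l$ times gives
\begin{equation}\label{eq:Gamma}
\Gamma_l(X/\e)=\beta_0(\xi)^{1-l}g_l+O(\e^2e^{-a|X|/2}),\qquad \xi=k_0X/r_l(X).
\end{equation}
Since $\bar S$ is bounded on $L^p$, we obtain $\tn{Q_l\delta_0}_p\le C$.

\paragraph{Square functions.}
For a symmetric band-limited operator $K$ put
\[
b_K(x,m)=|UK\delta_x|_m,\qquad \cQ_Kw(x)=\Big(\sum_mb_K(x,m)^2|w|_m^2\Big)^{1/2}.
\]
If $g$ is supported in $B_m$, then $|KU^tg(x)|\le b_K(x,m)\|g\|_{L^2}$.

Band limitation gives $\sum_mb_K(x,m)^2\le C\|K\|^2$. The operator $1_{B_m}U$ is Hilbert--Schmidt, uniformly, because $H^2(\Sigma)\subset L^\infty$. Hence also $\int b_K(x,m)^2dx\le C\|K\|^2$. Jensen's inequality now yields
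\begin{equation}\label{eq:schur}
\|\cQ_Kw\|_p\le C\|K\|\,\|w\|_p .
\end{equation}

Say that $(H_n)$ holds if $\tn{K_n\delta_0}_p\le C_{n,p}$ for all $p$. Assume $(H_n)$, and let $\lambda_m=\e^{2/p-1}\|b_{K_n}(\cdot,m)\|_p$. By stationarity and Lemma \ref{lem:face}(2),
\[
\E\int b_{K_n}(x,m)^pdx=\int_{[0,1]^2}\E\|UK_n\delta_x\|_p^p\,dx\le C\e^{p-2}.
\]
This holds for every exponent, and $\|b_{K_n}(\cdot,m)\|_2\le C$ surely. By interpolation, $\lambda_m$ has bounded moments of all orders.

We claim that for any random $w$ satisfying \eqref{eq:wt}, any $r\ge1$ and any $t>0$,
\begin{equation}\label{eq:avg}
\E\sum_m\lambda_m^r|w|_m^2\le C_t+t\,\tn w_p^p .
\end{equation}
The sites where $\lambda_m^r\le\la\e m\ra^{2\rho}$ contribute at most $C$, by \eqref{eq:wt}. At the other sites use Young's inequality in the form
\[
\lambda_m^r|w|_m^2\le t\,\e^{2-p}|w|_m^p+C_t\,\e^2\lambda_m^{rp/(p-2)} .
\]
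By Markov's inequality, the expectation of the last term on the event $\lambda_m^r>\la\e m\ra^{2\rho}$ is at most $C_t\e^2\la\e m\ra^{-3}$. The sum of these bounds is bounded, which proves \eqref{eq:avg}.

Minkowski's inequality gives $\|\cQ_{K_n}w\|_p^2\le\e^{2-4/p}\sum_m\lambda_m^2|w|_m^2$. By Jensen's inequality and \eqref{eq:avg} with $r=p$, it follows that under $(H_n)$
\begin{equation}\label{eq:near}
\tn{\cQ_{K_n}w}_p\le C_t+t\,\tn w_p\qquad\text{for every }t>0 .
\end{equation}

\paragraph{Proof of $(H_n)$.}
$(H_1)$ holds because $K_1=Q_1$. Assume $(H_i)$ for $i<n$. Apply \eqref{eq:sens2} to $P\delta_0$ and compare the coefficients of $s^{n-1}$:
\begin{equation}\label{eq:dK}
\partial_mK_n\delta_0=\sum_{i,l\ge1,\ i+l\le n}K_iU^t\tau_{n-i-l}\,w_l,\qquad w_l=UK_l\delta_0 .
\end{equation}
The Taylor coefficients $\tau_j$ of $\tau(s)$ are bounded and localized in $B_m$. In each term $i,l<n$, and $\tn{w_l}_p\le C$. Apply \eqref{eq:ES} at each $x$, integrate in $x$, and use \eqref{eq:near}. This gives $\tn{K_n\delta_0-\E K_n\delta_0}_p\le C$.

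For the mean, let $y_\nu=\E[\mathring SK_{\nu-1}\delta_0]$. Then
\begin{equation}\label{eq:mean}
\E K_n\delta_0=Q_n\delta_0+\sum_{\nu=2}^n(P\bar S)^{n-\nu}Py_\nu .
\end{equation}
Take a deterministic $g\in L^2$. Enumerate $\mathbb Z^2$, and expand $Sg$ and $K_{\nu-1}\delta_0$ in martingale differences. This gives
\[
(g,y_\nu)=\sum_m\E\big(\widetilde{\partial_mSg},\ \partial_mK_{\nu-1}\delta_0\big).
\]
The tilde denotes evaluation on a conditionally independent copy of all variables, given those up to and including $\zeta_m$. Insert \eqref{eq:sens} and \eqref{eq:dK}. Each resulting term is bounded by
\[
C|\tilde Ug|_m\,|\tilde UK_iU^t\tau_jw_l|_m
\le C|\tilde Ug|_m\,\|K_iU^t\tau_jw_l\|_p
\le C\e^{1-2/p}\,|\tilde Ug|_m\,\lambda_m|w_l|_m ,
\]
where $\lambda_m$ is associated with $K_i$. We used that $\tilde U$ is bounded for $\|\cdot\|_p$ whatever the faces. This inequality says that a wave is unlikely to return to the cell it left.

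For each $m$, $\tilde U$ has the law of $U$, so $\sum_m\E|\tilde Ug|_m^2\le C\|g\|_2^2$. The Cauchy--Schwarz inequality and \eqref{eq:avg} give $\|y_\nu\|_2\le C\e^{1-2/p}$. The sum in \eqref{eq:mean} is band-limited, so it obeys the same bound in $L^p$. This proves $(H_n)$.

\paragraph{Summation of all orders.}
Let $v=T(s)\varphi$ and $w=Uv$. The norm $\tn w_p$ is finite, since $\|w\|_p\le\|w\|_2\le C$. The operator $\E T(s)$ is a bounded Fourier multiplier, so the Hausdorff--Young inequality gives
\[
\|\E v\|_p\le C\|\hat\varphi\|_{L^{p/(p-1)}}\le C\e^{1-2/p}.
\]
By Lemma \ref{lem:face}(2), \eqref{eq:ES} and \eqref{eq:sens2},
\[
\tn w_p\le C\tn v_p\le C+C\tn{\cQ_{K(s)}w}_p .
\]
Split the series for $K(s)$ at $n_0$. Use \eqref{eq:near} for the first $n_0$ terms and \eqref{eq:schur} for the remainder:
\[
\tn w_p\le C_{n_0,t}+\big(C_{n_0}t+C(s_0\theta)^{n_0}\big)\tn w_p .
\]
Choose $n_0$ large and then $t$ small. The last term is absorbed in the left side, and the proof is complete. \qed

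\section{Proof of Theorem \ref{th:main}}\label{sec:pf2}

By Lemma \ref{lem:contr} and Corollary \ref{cor:trunc}, $Z^\e$ has bounded moments of all orders, and
\begin{equation}\label{eq:approx}
\limsup_{\e\to0}\Big\|Z^\e-\sum_{n\le n_0}Z_n^\delta\Big\|_{L^2(\Omega)}\le Cs_0^{-n_0}+o_{\delta\to0}(1).
\end{equation}
So we first fix $n_0$ and $\delta>0$ and compute the limiting moments of the finite sum. Until the last paragraph, $S=S^\delta$, and $\mathsf M$, $\bPhi_l$, $\sigma$, $\cB$ are built from $S^\delta$.

\paragraph{Chains.}
Substitute $S=\bar S+\mathring S$ in $Z_n^\delta$. The term without $\mathring S$ vanishes, because $\eta_\psi+\eta_\varphi\neq0$. The other terms are \emph{chains}
\begin{equation}\label{eq:chain}
\e^{-1}\big((P\bar S)^{l_m}\psi,\ \mathring SQ_{l_{m-1}}\mathring S\cdots Q_{l_1}\mathring S\,(P\bar S)^{l_0}\varphi\big),
\end{equation}
with $m\ge1$, $l_0,l_m\ge0$, $l_1,\dots,l_{m-1}\ge1$ and $\sum l_i=n$. We call the $m$ factors $\mathring S$ \emph{slots}. A factor $Q_l$ is a \emph{leg of index} $l$.

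For fixed $X$ and $y$, as $\e\to0$,
\begin{align}
[(P\bar S)^l\varphi](X/\e+y)&=\e\,e^{i\eta\cdot X/\e}\big(\bPhi_l(X)e^{i\eta\cdot y}+o(1)\big),\label{eq:loc1}\\
Q_l(X/\e+y)&=\e\,e^{ik_0r_l(X)/\e}\Big(\frac{e^{-ar_l(X)}}{2\pi ir_l(X)}\mathsf M(\xi)^{l-1}\Pi\,e^{i\xi\cdot y}+o(1)\Big),\label{eq:loc2}
\end{align}
where $\xi=k_0X/r_l(X)$. Both left sides are bounded by $C_N\e\la X\ra^{-N}\la y\ra^N$ for every $N$. For \eqref{eq:loc1}, expand the symbol at $\eta+\e\nu$; the rescaled Fourier transform converges in the Schwartz space. For \eqref{eq:loc2}, convolve \eqref{eq:Gamma} with the Schwartz kernel of $(\chi\Pi\bar S)^{l-1}\chi\Pi$. In particular, a chain with $m$ slots carries the factor $\e^m$.

\paragraph{Reduction to pairings.}
Consider the expectation of a product of chains, which we give the sign $+$, and of conjugated chains, which we give the sign $-$. Let $M$ be the total number of slots. Expand the expectation in cumulants. This gives a sum over partitions of the slots into blocks of size at least two.

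In each block write one integration variable as $X/\e$, and the others as offsets from it. The offsets are integrable against any polynomial, by Lemma \ref{lem:cum}. The variables $X$ are integrable, because each block is connected by legs to a beam. A partition with $B$ blocks therefore contributes $O(\e^{M-2B})$, and only pairings survive.

By dominated convergence a pairing contributes
\[
\int e^{i\Theta(X_1,\dots,X_B)/\e}F(X_1,\dots,X_B)\,dX+o(1),\qquad F\in L^1 .
\]
The phase $\Theta$ is the signed sum, over the chains, of
\[
\eta_\varphi\cdot X_{\rm first}+k_0\sum_{\rm legs}r_l(X_{\rm head}-X_{\rm tail})+\eta_\psi\cdot X_{\rm last}.
\]
It is real analytic. If it is not constant, its gradient is nonzero almost everywhere. The image of $F\,dX$ under $\Theta$ then has a density, and the integral tends to zero.

\paragraph{Pairings with constant phase.}
Suppose that $\Theta$ is constant. For two distinct blocks, let $n_l$ be the signed number of legs of index $l$ joining them. Differentiating $\Theta$ once in each of the two positions gives $\sum_ln_l\nabla^2r_l=0$. The eigenvalue of $\nabla^2r_l(X)$ in the direction $X^\perp$ is $1/r_l(X)$, and these functions are linearly independent. Hence all $n_l$ vanish. The linear terms must then cancel at each block.

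Suppose that the two slots of a block have the same sign. All legs from this block to other blocks have that sign, so there are none. The block is therefore a whole chain with two slots, or two chains with one slot each. Its linear term is $\pm d_b$ or $\pm(d_b+d_{b'})$, which is nonzero by hypothesis. This is a contradiction.

Thus every block pairs a $+$ slot with a $-$ slot. Since $n_l=0$, adjacent slots are paired with adjacent slots, and the indices of the legs agree. Each chain is therefore paired with a whole conjugated chain, either in the same order or in the reverse order. For $m=1$ the two orders coincide.

The linear terms cancel exactly in the following cases:
\begin{itemize}
\item $m=1$ and $\eta_\psi+\eta_\varphi=\eta_{\psi'}+\eta_{\varphi'}$;
\item $m\ge2$, the same order, and $(\eta_\psi,\eta_\varphi)=(\eta_{\psi'},\eta_{\varphi'})$;
\item $m\ge2$, the reverse order, and $(\eta_\psi,\eta_\varphi)=(\eta_{\varphi'},\eta_{\psi'})$.
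\end{itemize}
In these cases $\Theta=0$, and the integral factorizes over the couples of chains. This is Wick's rule for a circular Gaussian vector.

\paragraph{The value of a couple.}
At each block, the integral over the offsets is $\sigma$ evaluated on the plane waves in \eqref{eq:loc1} and \eqref{eq:loc2}; see \eqref{eq:sigdelta}. Couples with $m=1$ give the first term of \eqref{eq:cov}.

For $m\ge2$ and the same order, use $\xi$ as the variable for each leg. Then
\[
X_{\rm head}-X_{\rm tail}=\frac{l\xi}{\beta_0},\qquad r_l=\frac{lk_0}{\beta_0},\qquad \frac{dX_{\rm head}}{4\pi^2r_l^2}=\frac{d\xi}{(2\pi\beta_0)^2}.
\]
The two factors $(2\pi\beta_0)^{-1}$ turn the plane waves at the two ends of the leg into $f_{\alpha,\xi}$ and $f_{\alpha',-\xi}$. Paired slots lie on the same face, by independence. The factor $e^{-2ar_l}$ and the squared entries of $\mathsf M^{l-1}\Pi$ make up $l$ flights $\cF$ separated by the specular part of \eqref{eq:B}. Each interior block gives the diffuse part of \eqref{eq:B}, and the two end blocks give the sources. These couples are therefore exactly the terms obtained from $L(J^{\psi\psi'},J^{\varphi\varphi'})$ by expanding \eqref{eq:coh}, the Neumann series and \eqref{eq:B}.

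The operators $\mathring S$ and $Q_l$ are symmetric. So reversing a chain only exchanges its two beams, and the couples in reverse order give the terms of $L(J^{\psi\varphi'},J^{\varphi\psi'})$.

\paragraph{Conclusion.}
The finite sums in \eqref{eq:approx} converge jointly to a circular Gaussian vector. Its covariance is the part of the expansion of \eqref{eq:cov}, built from $S^\delta$, in which each chain has at most $n_0$ crossings. As $\delta\to0$ each of these finitely many terms converges, by Proposition \ref{prop:sigma}. Here the factors $e^{-2ak_0/\beta_0}$ dominate the negative powers of $\beta_0$. At $\delta=0$ the full expansion converges absolutely, so we may let $n_0\to\infty$. With \eqref{eq:approx} this proves convergence in law. The uniform moment bounds give convergence of all moments. \qed

\section{Proof of Theorem \ref{th:trap}}\label{sec:pf3}

The incident flux of a beam tends to $\beta_\alpha(\eta)\int|\Phi|^2$. The outgoing flux is $\sum_j\|1_{|\xi|<k_j}\beta_j^{-1/2}(\mathbf S\varphi)_j\|_2^2$. Since $\beta^{-1}S$ is bounded, the modes with $\beta_j<t$ carry a flux $O(t)$. It is thus enough to study $N=\|g(D)ST(1)\varphi\|_2^2$, where $g$ is real, diagonal, smooth and compactly supported in the outer part of $\mathcal D$.

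\paragraph{Self-averaging.}
Let $\phi$ be the complex conjugate of $g^2ST\varphi$, so that $\|\phi\|_2\le C$. By \eqref{eq:sens2},
\[
|\partial_mN|\le C\big(|W\phi|_m+|W\varphi|_m\big)|W\varphi|_m .
\]
Hence $\operatorname{Var}N\le C\,\E\sup_m|W\varphi|_m^2\le C\,\E\|W\varphi\|_4^2\le C\e$, by Proposition \ref{prop:deloc}.

\paragraph{The mean.}
In operator norm we may replace $ST(1)$ by $\sum_{n\le n_0}S^\delta(PS^\delta)^n$. Expand in $\bar S$ and $\mathring S$. The Fourier transform at $\xi$ of a term containing $\mathring S$ is a chain \eqref{eq:chain} with $\psi=\e e^{-i\xi\cdot x}\mathbf e_{\alpha}$, that is, with profile $1$. Section \ref{sec:pf2} applies to it, since the decay of $\varphi$ alone confines the blocks.

These chains are therefore bounded in $L^2(\Omega)$, uniformly in $\xi$ and $\eta$. The Fourier transform of the terms without $\mathring S$ has $L^1$ norm $O(\e)$, so the cross terms between the two kinds are negligible. For $\xi\ne\pm\eta$, only couples in the same order contribute to the second moment. Up to $o(1)$, they depend on $\e$ only through the factor
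\[
\exp\big(i[(l_0-l_0')\beta_0(\eta)+(l_m-l_m')\beta_0(\xi)]/\e\big).
\]
Integration in $\xi$ and against $I^{\rm in}(\eta)\,d\eta$ removes the couples with $l_0\ne l_0'$ or $l_m\ne l_m'$. In the same way it removes the products of purely specular terms with different numbers of crossings.

In the remaining terms the integral over the first position gives $\int|\Phi|^2$. After division by the incident flux, and as $\delta\to0$, they are the terms of $\sum_{n\le n_0}\cB(\cF\cB)^nI^{\rm in}$ integrated against $\beta g^2$. Letting $n_0\to\infty$ and $g^2\uparrow\beta^{-1}$, the mean outgoing power tends to $\int_{\rm outer}I$. Since $\cB$ conserves mass,
\[
\int I^{\rm in}-\int_{\rm outer}I=\int_{\rm inner}I-\int\cF I=\mathsf A(I^{\rm in}).
\]
This proves the first claim. Continuity on $L^1$ follows from the Neumann series.

\paragraph{Weak absorption.}
Let $I^{\rm in}=1$. Since $\cB1=1$, we have $0\le I\le1$. Moreover $\int_{|\xi|<k_0}k_0\beta_0^{-1}d\xi=2\pi k_0^2$, so $\mathsf A\le8\pi k_0^2a$.

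As $a\downarrow0$, $I$ increases to a limit $1-h$. Here $h\ge0$ satisfies $h=\cB\cF_0h$, where $\cF_0$ is the flight without absorption. Integrating over $\mathcal D$ shows that $h=0$ on the outer channels. If, say, face $1$ is non-flat, then
\[
0=h_{1^-}(\xi)\ge\int\cA_{1^-1^+}(\xi,\eta)h_{2^+}(\eta)\,d\eta .
\]
So $h_{2^+}=0$, by Proposition \ref{prop:pos}. Then $h_{1^+}=0$ as well, because face $1$ receives only $h_{2^+}$. Thus $I\uparrow1$ almost everywhere, and dominated convergence gives $\mathsf A/a\to8\pi k_0^2$. \qed

\appendix

\section{Proof of Lemma \ref{lem:face}}\label{app:face}

We work with one face. The roots $\beta_0^\kappa,\beta_j^\kappa$ lie in the closed first quadrant, and their squares differ by a nonzero constant. So $|\beta_0^\kappa+\beta_j^\kappa|\ge c\la\xi\ra$.

Near $|\xi|=k_i$, $i\in\{0,j\}$, the symbols of $G$, $E$ and $S^\flat$ have the form $g+\beta_i^\kappa g'$ with $g,g'$ smooth. This is seen by separating the even and odd parts in $\beta_i^\kappa$. Elsewhere they are smooth with bounded derivatives. For large $\xi$, the symbol of $G$ is the compression to $(-H,H)$ of $(-\partial_z^2+|\xi|^2-\kappa^2)^{-1}$. Hence these operators are bounded and uniformly continuous in $\kappa$, and $G$ maps $L^2$ to $H^2(\Sigma)$.

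\subsection{The Rellich estimate}

Let $\kappa=k$. For $g\in L^2(\Sigma)$ put $u=Gg$ and $f=(1-qG)g$. Then $u$ is outgoing and $\Delta u+k_V^2u=-f$, where $k_V$ is the wavenumber of the rough medium. Set
\[
D=\|f\|(\|u\|+\|\partial_zu\|),\qquad \mathcal E(z)=\int\big(|\partial_zu|^2-|\nabla_xu|^2+k_V^2|u|^2\big)dx .
\]
The real and imaginary parts of Green's formula give
\[
\int_\Sigma(|\nabla u|^2-k_V^2|u|^2)\le D,\qquad \int\Re\beta\,|\hat u(\xi,\pm H)|^2d\xi\le CD,
\]
where $\beta$ is the root on the corresponding side. Therefore
\[
0\le\mathcal E(\pm H)=\frac{2}{4\pi^2}\int(\Re\beta)^2|\hat u(\xi,\pm H)|^2d\xi\le CD,\qquad
\int_{-H}^H\mathcal E\,dz\ge2\|\partial_zu\|^2-D .
\]
Multiply the equation by $2\phi(z)\partial_z\bar u$, with $\phi$ real and affine, and take real parts. The term containing $k_V$ is integrated along vertical lines only, so $V$ need not be regular. We get
\[
[\phi\mathcal E]_{-H}^H-\int_{-H}^H\phi'\mathcal E\,dz-(k_0^2-k_j^2)\int\phi(V)|u(x,V(x))|^2dx=-2\Re\int_\Sigma f\phi\,\partial_z\bar u .
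\]
The choice $\phi=1$ gives $\int|u(x,V(x))|^2dx\le CD$. The choice $\phi=z$ then gives $\|\partial_zu\|^2\le CD$. Integrating vertically from the interface, we obtain $\|u\|^2\le CD$.

So $\|u\|\le C\|f\|$, and $\|g\|\le C\|(1-qG)g\|$. The transpose $1-Gq$ is injective: if $u=Gqu$, then $(1-qG)qu=0$, so $qu=0$ and $u=0$. Both operators are therefore invertible, with uniform bounds. A Neumann series extends this to $\kappa\in\cK$.

The remaining claims in (1) follow from $U=E+GqU$ and the explicit symbols. Claim (3) is the imaginary part of Green's formula for $Uv$.

\subsection{Weighted and $\ell^p$ estimates}

Let $\mathfrak A$ be the class of $L^2$-bounded operators $B$ such that
\begin{equation}\label{eq:alg}
\|wBw^{-1}-B\|\le C_\rho R^{-1/2},\qquad \|e^{i\nu\cdot x}Be^{-i\nu\cdot x}-B\|\le C|\nu|^{1/2}
\end{equation}
for all weights $w=\la(x-y)/R\ra^\rho$ with $|\rho|<1$, $R\ge1$, $y\in\R^2$, and all $\nu\in\R^2$.

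This class is closed under sums, products and transposes, and it contains $q$. It is also closed under bounded inverses. For the first inequality and large $R$, use a Neumann series; the weighted inverse agrees with the $L^2$ inverse because one of the two spaces contains the other. For bounded $R$ the weights are equivalent. We now show that $\mathfrak A$ contains $G$, $E$ and $S^\flat$. Their symbols are $\frac12$-H\"older, which gives the second inequality. For the first we may take $y=0$ and, by transposition, $\rho\ge0$.

A multiplier with bounded derivatives of all orders satisfies the first inequality with $R^{-1}$ in place of $R^{-1/2}$. Indeed,
\[
w(x)/w(x')-1=R^{-1}(x-x')\cdot\Xi(x,x'),
\]
where $\Xi$ and its derivatives are bounded. One integrates by parts in $\xi$ and applies the Calder\'on--Vaillancourt theorem.

It remains to treat $\chi\beta_i^\kappa$. Write it as $\sum_{n\ge0}g_n$, where $g_n$ is supported in an annulus of width $O(2^{-n})$ and $|\partial^\gamma g_n|\le C2^{n(|\gamma|-1/2)}$. If $\Im\kappa_i>0$, the sum stops at $2^{-n}\approx\Im\kappa_i$.

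For $2^n\le R$, rescaling the smooth case gives $\|wg_nw^{-1}-g_n\|\le C2^{n/2}/R$. For $2^n>R$, use the trace bound $\int_{|\xi|=t}|\hat f|^2\le2\|\hat f\|\|\nabla\hat f\|$. It yields
\[
R^{-1}\|(\nabla g_n)\hat f\|\le CR^{-1/2}\|\la x/R\ra f\| .
\]
So $g_n$ has norm $O(R^{-1/2})$ with the weight $\la x/R\ra$, and norm $O(2^{-n/2})$ without weight. By interpolation, $\|wg_nw^{-1}\|\le CR^{-\rho/2}2^{-n(1-\rho)/2}$. Both ranges of $n$ sum to $O(R^{-1/2})$. Hence $U,S\in\mathfrak A$, uniformly, and the weighted bound in (2) follows.

Finally let $B\in\mathfrak A$. Take a smooth dyadic partition of unity $(\phi_n)_{n\ge0}$ on $\R^2$, and set
\[
B^{(n)}=\frac1{4\pi^2}\int\hat\phi_n(\nu)\,e^{i\nu\cdot x}Be^{-i\nu\cdot x}d\nu .
\]
This multiplies the kernel of $B$ by $\phi_n(x-x')$. For $n\ge1$ we have $\int\hat\phi_n=0$, so \eqref{eq:alg} gives $\|B^{(n)}\|_{2\to2}\le C2^{-n/2}$, and $B=\sum B^{(n)}$.

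For large $n$, the restriction of $B^{(n)}f$ to the cell $m$ depends only on $f$ in an annulus $|x-m|\approx2^n$. This annulus has $O(4^n)$ cells. The bound with the weight $\la x-m\ra^{-\rho}$ thus gives $\|B^{(n)}\|_{\infty\to\infty}\le C2^{n(1-\rho)}$ for the cellwise norms. By interpolation,
\[
\|B^{(n)}\|_{p\to p}\le C2^{-n/p+n(1-\rho)(1-2/p)},
\]
which is summable when $\rho$ is close to $1$. Continuity in $\kappa$ follows by interpolating between the exponents $2$ and $2p$. \qed

\section{Proof of Propositions \ref{prop:sigma} and \ref{prop:pos}}\label{app:sigma}

\subsection{Existence and conservation}

For $\delta>0$, Lemma \ref{lem:cum} and stationarity show that the limit $\sigma^\delta$ exists. It is zero if $\eta_1+\eta_2\ne\eta_3+\eta_4$. Otherwise
\begin{equation}\label{eq:sigdelta}
\sigma^\delta=\iiint\E\Big[f_1(0)\cdot\mathring S^\delta(0,y)f_2(y)\ \overline{f_3(x')\cdot\mathring S^\delta(x',y')f_4(y')}\Big]dy\,dx'dy' .
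\end{equation}
For $|v_i|\le1$ we have $\|h_Rf_i\|_4\le CR^{1/2}$. By \eqref{eq:ES}, \eqref{eq:sens} and Lemma \ref{lem:face}(2) with $p=4$, $Y_R$ is bounded in $L^2(\Omega)$ and continuous in $\kappa\in\cK$, uniformly in $R\geq1$ and in the plane waves. So the limits $R\to\infty$ and $\delta\to0$ commute. The convergence of $\bar S^\delta$ follows from Lemma \ref{lem:face}(1).

Let $f=e^{i\eta\cdot x}\mathbf e_{\alpha'}$ with $|\eta|<k_{\alpha'}$. Take smooth functions $0\le g_\alpha\le\beta_\alpha^{-1/2}$, compactly supported in $|\xi|<k_\alpha$ and equal to $\beta_\alpha^{-1/2}$ where $\beta_\alpha\ge t$. For $\delta>0$, the field $e^{-i\eta\cdot x}\mathring S^\delta f$ is stationary, and its spectral density is given by \eqref{eq:sigdelta}. Therefore
\[
\lim_{R\to\infty}\frac{\E\|g(D)S^\delta h_Rf\|_2^2}{\|h_R\|_2^2}
=\sum_\alpha\Big[g_\alpha(\eta)^2|\bar S^\delta_{\alpha\alpha'}(\eta)|^2+\beta_{\alpha'}(\eta)\int g_\alpha^2\beta_\alpha\,\cA^\delta_{\alpha\alpha'}(\xi,\eta)\,d\xi\Big].
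\]
By Lemma \ref{lem:face}(1) and (3), the left side equals $\beta_{\alpha'}(\eta)+O(t)+o_{\delta\to0}(1)$. Letting $\delta\to0$ and then $t\to0$ proves conservation of mass.

Reciprocity gives $\cA_{\alpha\alpha'}(\xi,\eta)=\cA_{\alpha'\alpha}(-\eta,-\xi)$ and $\bar S_{\alpha\alpha'}(\xi)=\bar S_{\alpha'\alpha}(-\xi)$. Conservation of mass then implies $\cB1=1$. \qed

\subsection{Positivity}

Fix a bounded frequency interval and one cutoff $\chi$ that is admissible throughout it. Let $f_1=e^{i\xi\cdot x}\mathbf e_\alpha$ and $f_2=e^{i\eta\cdot x}\mathbf e_{\alpha'}$ belong to face $j$, with $\xi,\eta\ne0$ in the region where $\chi=1$. For $\Im\varpi>0$, let $F(\varpi)$ be $\sigma(f_1,f_2;f_1,f_2)$ computed with $\kappa_i=\varpi/c_i$.

The proof of Lemma \ref{lem:cum} is locally uniform in $\varpi$. So $F$ is continuous, and it is the locally bounded limit of $\E|Y_R|^2$. By the previous subsection it extends continuously to the real interval. Since $Y_R$ is holomorphic in $\varpi$ with values in $L^2(\Omega)$, $\log\E|Y_R|^2$ is subharmonic. By Fatou's lemma, so is $\log F$. By the two-constants theorem, either $F\equiv0$, or its zeros on the real interval form a null set.

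To exclude $F\equiv0$, take $\varpi=it$ with $t\downarrow0$. Then $|q|\le Ct^2$. By the maximum principle, the kernel of $G$ is positive and at most $e^{-ctr}/4\pi r$, where $r$ is the distance. So $G$ has norm $O(1/t)$ on $L^4(\Sigma)$. For every realization,
\[
|Uv-Ev|\le\sum_{n\ge1}(Ct^2G)^n|Ev|,
\]
and the right side has $L^4$ norm $O(t)\|Ev\|_{L^4}$. Apply \eqref{eq:ES} with the first formula in \eqref{eq:sens}. It shows that replacing $S$ by $\frac i2E^tqE$ changes $Y_R$ by $O(t^3)$ in $L^2(\Omega)$, in the limit $R\to\infty$.

As $t\to0$, the product of the two flat fields $Ef_1$ and $Ef_2$ tends to $e^{i(\xi+\eta)\cdot x}e^{sz}$. Here $s=\pm|\xi|\pm|\eta|$, with signs fixed by the channels. Hence $t^{-4}F(it)$ tends to a positive constant times
\[
\mathcal P(s,\xi+\eta),\qquad\text{where }\mathcal P(s,\cdot)\text{ is the spectral density of }x\mapsto\int_0^{V_j(x)}e^{sz}dz .
\]
The function $\mathcal P$ is real analytic on $\R^3$, because $V_j$ is bounded and has finite range of dependence. It is not identically zero, because $\mathcal P(0,\cdot)$ is the spectral density of the non-flat field $V_j$. So its zeros form a null set. The map $(\xi,\eta)\mapsto(s,\xi+\eta)$ is a submersion wherever $\xi$ and $\eta$ are not collinear. Thus $F\not\equiv0$ for almost every $(\xi,\eta)$, and Fubini's theorem completes the proof. \qed

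\end{document}
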